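\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\F{{\mathbb F}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cU{{\mathcal U}}
\def\Tr{\operatorname{Tr}}

\begin{document}
\title{Weak isomorphisms between noncommutative Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a countable group with the Haagerup property, for example a free group. We show that if a Bernoulli shift over $G$ on a tensor product of matrix algebras embeds in another, then the entropy of its base is at most that of the other. In particular, the tracial shifts with bases $M_2,M_3,M_4,\ldots$ are pairwise not weakly isomorphic, and so pairwise nonconjugate. The same monotonicity holds for Connes--St\o rmer shifts. By contrast, all nontrivial classical Bernoulli shifts over a nonamenable group are weakly isomorphic.
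\end{abstract}

\section{Introduction}

Entropy was invented to tell Bernoulli shifts apart. Over a nonamenable group it does only half of its usual job. It can rule out an isomorphism, but it cannot rule out a factor map, because all nontrivial Bernoulli shifts factor onto one another [Bo11, Bo19]. We study the same two questions for Bernoulli shifts on von Neumann algebras, and find that entropy does the whole job there. We begin with the definitions.

Throughout, $G$ is a countably infinite group with identity $e$. A {\em system} is a triple $(G,M,\varphi)$, where $M$ is a von Neumann algebra with separable predual, $\varphi$ is a faithful normal state, and $G$ acts on $M$ by automorphisms preserving $\varphi$. An {\em embedding} of one system in another is a unital normal $*$-homomorphism that is equivariant and state-preserving, and whose image is the range of a state-preserving conditional expectation. The last condition is automatic when the states are traces. Two systems are {\em isomorphic}, or {\em conjugate}, if there is a surjective embedding from one to the other. They are {\em weakly isomorphic} if each embeds in the other. An embedding $L^\infty(Y)\to L^\infty(X)$ is the same as a factor map $X\to Y$, so these notions extend the classical ones.

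A {\em base} is a finite-dimensional $C^*$-algebra $A$ with a faithful state $\varphi$. The {\em Bernoulli shift} with this base is the action of $G$ on the von Neumann tensor product $(A,\varphi)^{\otimes G}$ that translates the tensor factors. Write
$$A=\bigoplus_{i\in I}M_{n_i},\qquad \varphi(a)=\sum_{i\in I}p_i\Tr(\rho_ia_i),$$
where $M_n$ is the algebra of $n\times n$ matrices, $(p_i)$ is a probability vector and the $\rho_i$ are density matrices. The {\em quantum entropy} of the base is
$$q(A,\varphi)=-\sum_{i\in I}p_i\Tr(\rho_i\log\rho_i).$$
It vanishes when $A$ is commutative. When $A$ is a factor, that is, a single matrix algebra, it is the von Neumann entropy of $\varphi$. The shift whose base is $M_d$ with its trace is called the {\em $d$-shift}; here $q=\log d$.

The group $G$ has the {\em Haagerup property} if the constant function $1$ is a pointwise limit of positive definite functions on $G$ that vanish at infinity. Examples include free groups [Ha79], amenable groups, surface groups, Coxeter groups, lattices in $SO(n,1)$ and $SU(n,1)$, and finite products of these [CCJJV01]. The principal theorem of this paper is the following.

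\begin{thm}\label{thm:main}
Suppose that $G$ has the Haagerup property. If the Bernoulli shift over $G$ with base $(B,\psi)$ embeds in the one with base $(A,\varphi)$, then
$$q(B,\psi)\le q(A,\varphi).$$
The inequality is strict if $A$ is a factor and $B$ is not. In particular, the $D$-shift does not embed in the $d$-shift when $D>d$, and the $d$-shifts are pairwise nonconjugate.
\end{thm}

As far as we know, it was open even whether the $2$-shift and the $3$-shift over the free group $\F_2$ are conjugate.

The {\em Connes--St\o rmer shift} with base $(M_d,\varphi)$, $d\ge2$, is the restriction of the Bernoulli shift to the centralizer of the product state. It is an action of $G$ on the hyperfinite II$_1$ factor.

\begin{thm}\label{thm:CS}
Suppose that $G$ has the Haagerup property. If the Connes--St\o rmer shift over $G$ with base $(M_D,\psi)$ embeds in the one with base $(M_d,\varphi)$, then the von Neumann entropy of $\psi$ is at most that of $\varphi$.
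\end{thm}

Over a nonamenable group, theorem \ref{thm:main} can be the only obstruction. Call a base {\em dyadic} if its state is a trace and each $n_i$ belongs to $\{1,2,4,8,\ldots\}$. Every commutative base is dyadic.

\begin{thm}\label{thm:dyadic}
Suppose that $G$ is nonamenable and has the Haagerup property. Two Bernoulli shifts over $G$ with dyadic bases are weakly isomorphic if and only if the bases have the same quantum entropy and either both or neither of them are factors.
\end{thm}

So there is a weak isomorphism class for every value $q\in[0,\infty)$, and the nontrivial classical shifts all lie in one class, with $q=0$. Finally, some hypothesis on the group is needed.

\begin{thm}\label{thm:example}
Suppose that for some finite field $K$ there are $a,b\in K[G]$ with $ab=1\ne ba$. Let $d=2|K|$. Then for every $D$, the $D$-shift over $G$ embeds in the $d$-shift.
\end{thm}

A finitely presented group with this property is constructed in the recent preprint [OA26]. We do not know whether theorem \ref{thm:main} holds for all sofic groups, or even for $SL_3(\Z)$.

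Here is the background to these results. For $G=\Z$, Connes and St\o rmer [CS75] extended Kolmogorov--Sinai entropy to trace-preserving automorphisms in order to distinguish the $d$-shifts. They also computed it for the shifts that now bear their names. Their entropy was extended to general states in [CNT87]. Like the classical one, it is an average over long intervals, and so it is tied to amenability. A counterpart of Ornstein's theorem, that Connes--St\o rmer shifts of equal entropy are isomorphic, appears in the preprint [Pr26]; we do not use it.

For nonamenable groups, Ornstein and Weiss [OW87] found a factor map over $\F_2$ from the classical shift on two symbols to the one on four. Starting from this map, Bowen [Bo11] showed that the nontrivial classical shifts form a single weak isomorphism class whenever $G$ contains $\F_2$. He later extended this to all nonamenable groups [Bo19]. He also showed that base entropy nevertheless remains an isomorphism invariant over free groups [Bo10a] and over sofic groups [Bo10b]. In the noncommutative setting, Popa [Po06] distinguished certain Connes--St\o rmer shifts over groups with the relative property (T). His invariant is the multiplicative group generated by the ratios of the eigenvalues of the state, which is trivial for every $d$-shift.

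Sofic entropy does not carry over in any evident way. A classical factor map can be approximated by a local rule, and the rule can be evaluated at all vertices of a finite graph at once. Local approximations to commuting matrix algebras only nearly commute, so they have no joint state on the finite graph.

Our proof uses no finite models. In the standard representation, each site of the embedded shift has a mirror image, which is entangled with the ambient shift. We order the sites at random and let each mirror site send to each ambient site a mass equal to their conditional mutual information. An ambient site receives on average at most $2q(A,\varphi)$. The difficulty is to show that a mirror site sends nearly $2q(B,\psi)$, and this takes two ingredients. The first is monogamy of entanglement: conditioning on distant sites cannot make the mirror site less uncertain. This is the step that has no analogue for the Ornstein--Weiss map. The second is a Gaussian random order along which little mass escapes to infinity. The Haagerup property is used only to construct this order.

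Several of the tools are borrowed. Entropy along an invariant random order goes back to Kieffer [Ki75]; see also [AMR21]. The mass transport principle is as in [BLPS99]. The negative of a conditional entropy is the coherent information of [SN96]. In one dimension, the flow of quantum information under an automorphism is measured by the index of [GNVW12], which is expressed through mutual information in [RWW22]. Integration by parts is a standard way to locate an extremum of a Gaussian field; see [Ch14].

\section{Conditional entropy from commuting algebras}\label{sec:entropy}

Fix a separable Hilbert space $\cH$ and a unit vector $\Omega\in\cH$, with vector state $\omega$. In this section an {\em algebra} is a von Neumann algebra on $\cH$, and $\cK\vee\cK'$ is the algebra generated by $\cK$ and $\cK'$. An algebra is {\em AFD} if it is generated by an increasing sequence of finite-dimensional algebras. Abelian algebras are AFD, and so is the algebra generated by countably many pairwise commuting AFD algebras.

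If $P$ is a finite-dimensional algebra, let $S(P)$ be the von Neumann entropy of $\omega|_P$. It is computed from the density of $\omega|_P$ with respect to the trace that is $1$ on every minimal projection. Let $Z(P)$ be the center of $P$. The quantum entropy of $\omega|_P$ is
$$q(P)=S(P)-S(Z(P)).$$

\begin{defn}
Let $P$ be finite-dimensional and let $\cK$ commute with $P$. Then $a\otimes b\mapsto\omega(ab)$ is a normal state on $P\otimes\cK$. Let $I(P:\cK)$ be its relative entropy, in the sense of Araki, with respect to $\omega|_P\otimes\omega|_{\cK}$. The {\em conditional entropy} of $P$ given $\cK$ is
$$H(P|\cK)=S(P)-I(P:\cK).$$
If $\cK$ is finite-dimensional, then $H(P|\cK)=S(P\vee\cK)-S(\cK)$. This number can be negative.
\end{defn}

The following properties are standard.

\begin{lem}\label{lem:rules}
Let $P$ and $Q$ be finite-dimensional, and let $\cK,\cK',\cK_n$ be AFD algebras commuting with $P$.
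\begin{enumerate}
\item If $\cK\subset\cK'$, then $H(P|\cK')\le H(P|\cK)\le S(P)$. Moreover, $H(P|\cK)=S(P)$ only if $\omega(ab)=\omega(a)\omega(b)$ for all $a\in P$ and $b\in\cK$.
\item If the $\cK_n$ increase and generate $\cK$, then $H(P|\cK_n)\to H(P|\cK)$.
\item (Monogamy.) If $\cK$ commutes with $\cK'$, then $H(P|\cK)+H(P|\cK')\ge0$. In particular, $|H(P|\cK)|\le S(P)$.
\item (Chain rule.) If $Q$ commutes with $P$ and $\cK$, then
$$H(P\vee Q|\cK)=H(Q|\cK)+H(P|\cK\vee Q).$$
\end{enumerate}
\end{lem}

\begin{proof}
Relative entropy of normal states is nonnegative and vanishes only for equal states. It decreases under restriction to a subalgebra, and it converges along an increasing sequence of subalgebras that generate; see [Ko86] or [OP93, chapter 5]. This gives (1) and (2).

By (2), it is enough to prove (3) and (4) when $\cK$ and $\cK'$ are finite-dimensional. For (3), pull $\omega$ back to $P\otimes\cK\otimes\cK'$ by multiplication, and realize each of the three algebras by block diagonal matrices. The density of the pulled back state is a density matrix on a tensor product of three Hilbert spaces. Its partial traces are the densities of the restricted states. Now (3) is the inequality
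$$S(P\vee\cK)+S(P\vee\cK')\ge S(\cK)+S(\cK')$$
of Lieb and Ruskai [LR73]. Taking $\cK'=\C$ gives the bound on $|H(P|\cK)|$. For finite-dimensional $\cK$, (4) is immediate from the formula in the definition.
\end{proof}

In (3), the algebras $\cK$ and $\cK'$ are allowed to share a central subalgebra. For instance, if $\cC$ is abelian and commutes with $P$, then taking $\cK=\cK'=\cC$ gives $H(P|\cC)\ge0$.

Now let $\varphi$ be a faithful normal state on $M$, let $(\cH,\Omega)$ be its GNS representation, and let $J$ be the modular conjugation. Thus $JMJ=M'$. By Takesaki's theorem [Ta72], a subalgebra $N\subset M$ is the range of a $\varphi$-preserving conditional expectation exactly when it is invariant under the modular group of $\varphi$. In that case the modular group and the modular conjugation restrict to those of $(N,\varphi|_N)$. We call such a subalgebra {\em modular}.

\begin{lem}\label{lem:mirror}
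If $N\subset M$ is finite-dimensional and modular, then $H(JNJ|N)=-q(N)$.
\end{lem}

\begin{proof}
Write $N=\bigoplus_iM_{n_i}$, and let $\bigoplus_ip_i\rho_i$ be the density of $\varphi|_N$. Since $N$ is modular, $N\Omega$ is invariant under $J$ and carries the standard representation of $N$. So we may identify $N\Omega$ with $\bigoplus_iM_{n_i}$, with the Hilbert--Schmidt inner product, in such a way that $\Omega=\bigoplus_i(p_i\rho_i)^{1/2}$, $N$ acts on the left and $JNJ$ acts on the right.

The resulting state on $N\otimes JNJ$ vanishes on the block $(i,j)$ when $i\ne j$. On the block $(i,i)$ it is $p_i$ times a pure state. Hence
$$S(N\vee JNJ)=-\sum_ip_i\log p_i=S(Z(N)).$$
Subtracting $S(N)$ proves the lemma.
\end{proof}

\section{Random orders from positive definite functions}\label{sec:order}

An injective function $\xi:G\to\R$ orders $G$. The {\em past} of $h\in G$ is
$$T_h=\{g\in G:~\xi(g)<\xi(h)\}.$$
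A random function is {\em stationary} if its law is invariant under the shift action $(g\xi)(f)=\xi(g^{-1}f)$.

\begin{defn}
Let $W\subset G$ be finite and nonempty. A collection $\cU$ of subsets of $G$ is a {\em $W$-family} if
\begin{itemize}
\item every set containing a member of $\cU$ is in $\cU$;
\item every member of $\cU$ contains a finite member of $\cU$;
\item $W\in\cU$, and every member of $\cU$ intersects $W$.
\end{itemize}
An element $h\in G$ is {\em pivotal} for $\cU$ if $T_h\notin\cU$ and $T_h\cup\{h\}\in\cU$.
\end{defn}

As $t$ grows, the set $\{\xi\le t\}$ enters $\cU$ at some threshold. There need not be a pivotal element, because the threshold may only be approached along larger and larger finite members of $\cU$. The next lemma gives an order for which this is unlikely, uniformly in $\cU$.

\begin{lem}\label{lem:pivotal}
Suppose that $G$ has the Haagerup property. Let $W\subset G$ be finite and nonempty, and let $\epsilon>0$. Then there is a stationary, almost surely injective random function $\xi:G\to\R$ such that each $W$-family has a pivotal element with probability at least $1-\epsilon$.
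\end{lem}

\begin{proof}
Choose a real positive definite function $\kappa$ on $G$ that vanishes at infinity and satisfies
$$\kappa(e)=1,\qquad \sum_{g\in W}2(1-\kappa(g))<\epsilon^2/4.$$
After replacing $\kappa$ by $(1-t)\kappa+t\delta_e$ for a small $t>0$, we may assume that the kernel $\kappa(g^{-1}h)$ is strictly positive definite. Let $\xi$ be the centered Gaussian field with this covariance. It is stationary and almost surely injective.

Let $\cU$ be a $W$-family, and let $W\subset G_1\subset G_2\subset\cdots$ be finite sets with union $G$. Define
$$\tau_n=\min\Big\{\max_{g\in F}\xi(g):~F\in\cU,~F\subset G_n\Big\}.$$
The sequence $\tau_n$ is nonincreasing. Because $W\in\cU$ and every member of $\cU$ intersects $W$,
\begin{equation}\label{eqn:squeeze}
\min_{g\in W}\xi(g)\le\tau_n\le\max_{g\in W}\xi(g).
\end{equation}

The variable $\tau_n$ is a Lipschitz function of $(\xi(g))_{g\in G_n}$. Almost surely $\tau_n=\xi(h_n)$ for a unique $h_n\in G_n$. This element depends only on the order of the coordinates. So the derivative of $\tau_n$ with respect to $\xi(g)$ is $1$ if $g=h_n$ and $0$ otherwise. Gaussian integration by parts gives
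$$\E[\xi(e)\tau_n]=\sum_{g\in G_n}\kappa(g)\,\E\Big[\frac{\partial\tau_n}{\partial\xi(g)}\Big]=\E[\kappa(h_n)].$$
By \eqref{eqn:squeeze} and the Cauchy--Schwarz inequality,
$$\E[1-\kappa(h_n)]=\E\big[\xi(e)(\xi(e)-\tau_n)\big]\le\Big(\sum_{g\in W}\E\big[(\xi(e)-\xi(g))^2\big]\Big)^{1/2}<\epsilon/2.$$

The set $L=\{g:\kappa(g)\ge1/2\}$ is finite. Since $\kappa\le1$, Markov's inequality shows that $h_n\in L$ with probability at least $1-\epsilon$, for each $n$. Hence with probability at least $1-\epsilon$ we have $h_n\in L$ for infinitely many $n$. On this event some $h$ equals $h_n$ infinitely often, and by monotonicity $\tau_n=\xi(h)$ for all large $n$. This says that $T_h\cup\{h\}$ contains a member of $\cU$, while $T_h$ contains no finite member of $\cU$. So $h$ is pivotal.
\end{proof}

\section{Mass transport of entanglement}\label{sec:transport}

Return to the setting of \S\ref{sec:entropy}, and let $g\mapsto U_g$ be a unitary representation of $G$ on $\cH$ that fixes $\Omega$. For an algebra $P$ and a set $S\subset G$, write $P_g=U_gPU_g^*$ and $P_S=\bigvee_{g\in S}P_g$, with $P_\emptyset=\C$. We say that $P$ has {\em commuting translates} if $P_g$ commutes with $P_h$ whenever $g\ne h$.

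\begin{prop}\label{prop:transport}
Suppose that $G$ has the Haagerup property. Let $P$ and $Q$ be finite-dimensional algebras with commuting translates, and let $\cC$ be a $G$-invariant abelian algebra. Assume that $P_G$, $Q_G$ and $\cC$ commute with one another. Then for every finite nonempty $F\subset G$,
$$-H(P|\cC\vee Q_G)\le\frac{1}{|F|}H(Q_F|\cC).$$
\end{prop}

\begin{proof}
The right side is nonnegative, so we may assume that the left side is positive. Fix $0<c<-H(P|\cC\vee Q_G)$ and $\epsilon>0$. By lemma \ref{lem:rules}(2), there is a finite nonempty $W\subset G$ with
\begin{equation}\label{eqn:local}
H(P|\cC\vee Q_W)<-c.
\end{equation}
Let $\xi$ be given by lemma \ref{lem:pivotal} for $W$ and $\epsilon$, and let $T_h$ be the past of $h$ for $\xi$. Independently of $\xi$, give the elements of $G$ independent uniform labels in $[0,1]$, and let $S_g$ be the past of $g$ for these labels.

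For $S,T\subset G$, put $\cK(S,T)=\cC\vee P_S\vee Q_T$. The conditional entropies below are Borel functions of $(S,T)$, since by lemma \ref{lem:rules}(2) they are limits of functions of finitely many coordinates. Define the mass sent from $g$ to $h$ by
\begin{align}
m(g,h)&=H\big(P_g\big|\cK(S_g,T_h)\big)-H\big(P_g\big|\cK(S_g,T_h\cup\{h\})\big)\label{eqn:send}\\
&=H\big(Q_h\big|\cK(S_g,T_h)\big)-H\big(Q_h\big|\cK(S_g\cup\{g\},T_h)\big).\label{eqn:receive}
\end{align}
The two expressions agree by the chain rule, and they are nonnegative by lemma \ref{lem:rules}(1). Both orders are stationary, and $\omega$ and $\cC$ are invariant. So $\E[m(e,h)]=\E[m(h^{-1},e)]$ for all $h$, and therefore
\begin{equation}\label{eqn:MTP}
\E\sum_{h\in G}m(e,h)=\E\sum_{g\in G}m(g,e).
\end{equation}

We first bound the mass sent from below. Condition on the labels, and define
$$u(T)=-H\big(P\big|\cK(S_e,T)\big),\qquad T\subset G.$$
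This function is increasing in $T$, and $u(T)$ is the supremum of its values on the finite subsets of $T$. By \eqref{eqn:local}, $u(W)>c$. If $T$ is disjoint from $W$, then $\cK(S_e,T)$ commutes with $\cC\vee Q_W$, so monogamy gives
$$u(T)\le H(P|\cC\vee Q_W)<-c.$$
It follows that $\cU_a=\{T:u(T)>a\}$ is a $W$-family for every $a\in[-c,c]$. By \eqref{eqn:send},
$$m(e,h)=u(T_h\cup\{h\})-u(T_h),$$
which is the Lebesgue measure of the set of $a\in\R$ for which $h$ is pivotal for $\cU_a$. The families $\cU_a$ depend only on the labels, which are independent of $\xi$. So lemma \ref{lem:pivotal} and Fubini's theorem give
\begin{equation}\label{eqn:lower}
\E\sum_{h\in G}m(e,h)\ge2c(1-\epsilon).
\end{equation}

Next we bound the mass received from above. The function $S\mapsto H(Q|\cK(S,T_e))$ is decreasing, and $S_g\cup\{g\}\subset S_{g'}$ whenever $g$ has a smaller label than $g'$. Summing \eqref{eqn:receive} over any finite set of elements $g$, in the order of their labels, shows that
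$$\sum_{g\in G}m(g,e)\le H\big(Q\big|\cK(\emptyset,T_e)\big)-H\big(Q\big|\cK(G,T_e)\big).$$
Let $T_e^+=\{g:\xi(g)>\xi(e)\}$. The algebras $\cK(G,T_e)$ and $\cK(\emptyset,T_e^+)$ commute with each other and with $Q$. By monogamy again,
$$\sum_{g\in G}m(g,e)\le H(Q|\cC\vee Q_{T_e})+H(Q|\cC\vee Q_{T_e^+}).$$
On the other hand, the chain rule on $F$, in the order given by $\xi$, yields
$$H(Q_F|\cC)=\sum_{f\in F}H(Q_f|\cC\vee Q_{F\cap T_f})\ge\sum_{f\in F}H(Q_f|\cC\vee Q_{T_f}).$$
By stationarity, each term on the right has the same expectation as $H(Q|\cC\vee Q_{T_e})$. That expectation is therefore at most $H(Q_F|\cC)/|F|$. The same argument with $-\xi$ in place of $\xi$ applies to $T_e^+$. Hence
\begin{equation}\label{eqn:upper}
\E\sum_{g\in G}m(g,e)\le\frac{2}{|F|}H(Q_F|\cC).
\end{equation}

Combining \eqref{eqn:MTP}, \eqref{eqn:lower} and \eqref{eqn:upper} gives $c(1-\epsilon)\le H(Q_F|\cC)/|F|$. Now let $\epsilon\to0$ and let $c$ increase to $-H(P|\cC\vee Q_G)$.
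\end{proof}

\section{Weak isomorphisms}\label{sec:weak}

Given a system $(G,M,\varphi)$, we work in the GNS representation of $\varphi$. The action is implemented by unitaries $U_g$ that fix $\Omega$ and commute with $J$. The next result is a generator theorem in the manner of Kolmogorov and Sinai. It does not require $\varphi$ to be a product state.

\begin{prop}\label{prop:generator}
Suppose that $G$ has the Haagerup property and that $(G,M,\varphi)$ is a system. Let $A,N\subset M$ be finite-dimensional subalgebras with commuting translates, with $N$ modular. Let $\cC\subset M'$ be a $G$-invariant abelian algebra that commutes with $JNJ$, and assume that $M\subset\cC\vee A_G$. Then for every finite nonempty $F\subset G$,
$$q(N)\le\frac{1}{|F|}H(A_F|\cC).$$
In particular, if $M$ is generated by $A_G$ and the center of $M$, then $q(N)\le q(A)$.
\end{prop}

\begin{proof}
Put $P=JNJ$ and $Q=A$. The algebras $P_g=JN_gJ$ commute with one another, with $M$ and with $\cC$. So proposition \ref{prop:transport} applies. Since $N\subset\cC\vee A_G$, lemmas \ref{lem:rules}(1) and \ref{lem:mirror} give
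$$H(P|\cC\vee A_G)\le H(P|N)=-q(N).$$
This proves the first statement.

For the second, let $\cC$ be the center of $M$ and let $F=\{e\}$. An element of $Z(A)$ commutes with every translate of $A$, so $Z(A)\subset\cC$. Hence $H(A|\cC)\le H(A|Z(A))=q(A)$.
\end{proof}

Thus Sinai's way of defining entropy, as a supremum, works in this setting. The supremum of $q(N)$ over all finite-dimensional modular subalgebras $N$ with commuting translates is monotone under embeddings. On a Bernoulli shift it equals the quantum entropy of the base.

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $M=(A,\varphi)^{\otimes G}$, and identify $A$ with the tensor factor at $e$. Let $\pi:(B,\psi)^{\otimes G}\to M$ be an embedding, and let $N$ be the image of the tensor factor at $e$. Then $N$ has commuting translates and $q(N)=q(B,\psi)$. The modular group of a product state preserves each tensor factor, and $\pi$ intertwines the modular groups. So $N$ is modular, and proposition \ref{prop:generator} gives $q(B,\psi)\le q(A,\varphi)$.

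Suppose that $A$ is a factor and that equality holds. Apply proposition \ref{prop:generator} with $\cC=JZ(N)_GJ$. This algebra is abelian and invariant, and it commutes with $JNJ$. For every finite nonempty $F$,
$$|F|\,q(N)\le H(A_F|\cC)\le S(A_F)=|F|\,q(A)=|F|\,q(N).$$
By lemma \ref{lem:rules}(1), $\omega(az)=\omega(a)\omega(z)$ for all $z\in\cC$ and $a\in\bigcup_FA_F$. The vectors $a^*\Omega$ are dense, so $z\Omega=\omega(z)\Omega$. Since $\Omega$ is separating for $M'$, every $z\in\cC$ is a scalar. Hence $B$ is a factor.
\end{proof}

The single-site part of a centralizer is usually commutative, so for Connes--St\o rmer shifts we group the sites into random blocks. We will use the following form of Hopf's lemma [KM04, \S7]. Let $G$ act ergodically on a standard probability space $X$, and let $E',E\subset X\times\N$ be measurable sets of finite measure, where $\N$ carries counting measure. If the measure of $E'$ is at most that of $E$, then there is a measurable injection $E'\to E$, defined almost everywhere, that keeps the first coordinate in its $G$-orbit. Such a map is measure-preserving.

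\begin{proof}[Proof of theorem \ref{thm:CS}]
Let $R_\psi$ and $R_\varphi$ be the two centralizers, and let $\pi:R_\psi\to R_\varphi$ be an embedding. Let $s$ be the von Neumann entropy of $\psi$, and fix $n\ge1$. For $F\subset G$ with $|F|=n$, let $C_F$ be the commutant in $M_D^{\otimes F}$ of the density matrix of $\psi^{\otimes F}$. Then $C_F\subset R_\psi$ and $S(C_F)=ns$. The density matrix has at most $(n+1)^D$ distinct eigenvalues, so
\begin{equation}\label{eqn:types}
q(C_F)\ge ns-D\log(n+1).
\end{equation}

Let $(Y,\nu)$ be a nontrivial classical Bernoulli shift over $G$, and choose $Y_0\subset Y$ of measure $1/n$. By Hopf's lemma there are measurable maps $\gamma_1,\ldots,\gamma_n:Y_0\to G$ such that $(y,i)\mapsto\gamma_i(y)^{-1}y$ is injective. Put $F(y)=\{\gamma_1(y),\ldots,\gamma_n(y)\}$, a set of $n$ elements. For almost every $y\in Y$ the blocks
$$gF(g^{-1}y),\qquad g\in G,\quad g^{-1}y\in Y_0,$$
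are pairwise disjoint. Indeed, if $h=g\gamma_i(g^{-1}y)$, then $h^{-1}y$ determines $i$ and $g^{-1}y$. So it determines $\gamma_i(g^{-1}y)$, and hence $h$ determines $g$.

Let $Y_F=\{y\in Y_0:F(y)=F\}$. For a finite collection $\cF$ of sets $F$ with $\nu(Y_F)>0$, define
$$N_{\cF}=\C1+\sum_{F\in\cF}C_F\otimes1_{Y_F}~\subset~R_\psi\,\overline{\otimes}\,L^\infty(Y).$$
This algebra is finite-dimensional. It has commuting translates because the blocks are disjoint, and
$$q(N_{\cF})=\sum_{F\in\cF}\nu(Y_F)\,q(C_F).$$
Its image under $\pi\otimes\mathrm{id}$ lies in $M=(M_d,\varphi)^{\otimes G}\,\overline{\otimes}\,L^\infty(Y)$. The image is fixed pointwise by the modular group, so it is modular. Since $M$ is generated by its center and the translates of $M_d$, proposition \ref{prop:generator} gives $q(N_{\cF})\le q(M_d,\varphi)$. Letting $\cF$ increase and using \eqref{eqn:types}, we obtain
$$s-\frac{D\log(n+1)}{n}\le q(M_d,\varphi).$$
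Now let $n\to\infty$.
\end{proof}

For the positive direction we need Bowen's theorem: over a nonamenable group, each nontrivial classical Bernoulli shift factors onto every classical Bernoulli shift [Bo19]. When $G$ contains $\F_2$ this is the theorem of [Bo11].

\begin{lem}\label{lem:converse}
Let $G$ be nonamenable. Let $(A,\varphi)$ and $(B,\psi)$ be dyadic bases such that $A$ is not a factor and $q(B,\psi)\le q(A,\varphi)$. Then the Bernoulli shift with base $(B,\psi)$ embeds in the one with base $(A,\varphi)$.
\end{lem}

\begin{proof}
Write $A=\bigoplus_{i\in I}M_2^{\otimes k(i)}$, with weights $p=(p_i)$, and let $X=(I^G,p^G)$. For $x\in X$, put
$$\Sigma(x)=\{(g,j):~g\in G,~1\le j\le k(x(g))\}.$$
Then $(A,\varphi)^{\otimes G}$ is the direct integral over $X$ of the tracial algebras $M_2^{\otimes\Sigma(x)}$. An element $f\in G$ carries the tensor factor $(g,j)$ over $x$ to the tensor factor $(fg,j)$ over $fx$. Define $k'$, $X'$ and $\Sigma'$ in the same way for $B$.

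Since $A$ is not a factor, $X$ is nontrivial, and Bowen's theorem gives a factor map $\Phi:X\to X'$. The subsets
$$E=\{(x,j):1\le j\le k(x(e))\},\qquad E'=\{(x,j):1\le j\le k'(\Phi(x)(e))\}$$
of $X\times\N$ have measures $q(A,\varphi)/\log2$ and $q(B,\psi)/\log2$. By Hopf's lemma there is a measurable injection $E'\to E$ of the form
$$(x,j)\mapsto\big(\gamma(x,j)^{-1}x,~l(x,j)\big),\qquad\gamma(x,j)\in G.$$
Define $\iota_x:\Sigma'(\Phi(x))\to\Sigma(x)$ by
$$\iota_x(g,j)=\big(g\gamma(g^{-1}x,j),~l(g^{-1}x,j)\big).$$
These maps are equivariant. They are also injective, for almost every $x$. Indeed, if $\iota_x(g,j)=(h,l)$, then $(g^{-1}x,j)$ is the preimage of $(h^{-1}x,l)$ in $E'$, and this determines $j$ and $h^{-1}g$.

Each $\iota_x$ induces a trace-preserving inclusion $M_2^{\otimes\Sigma'(\Phi(x))}\to M_2^{\otimes\Sigma(x)}$. Pulling a section back along $\Phi$ and applying these inclusions gives the required embedding.
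\end{proof}

\begin{proof}[Proof of theorem \ref{thm:dyadic}]
The conditions are necessary by theorem \ref{thm:main}, applied in both directions. Suppose they hold. If both bases are factors, they are tracial matrix algebras of the same size, and the shifts are isomorphic. If neither is a factor, apply lemma \ref{lem:converse} in both directions.
\end{proof}

\section{Embeddings from one-sided inverses}\label{sec:example}

It remains to construct embeddings that increase entropy. A one-sided inverse in the group ring gives infinitely many independent copies of a nonzero submodule of $K[G]$. We turn these copies into commuting matrix algebras.

\begin{proof}[Proof of theorem \ref{thm:example}]
Let $\ell$ be the characteristic of $K$. Regard $V=K[G]$ as a vector space over $\Z/\ell\Z$, with $G$ acting by left multiplication. Choose a basis of $K$ over $\Z/\ell\Z$. Its translates form a basis of $V$, and we let $\langle\cdot,\cdot\rangle$ be the corresponding dot product.

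The maps $\alpha(u)=ub$ and $\beta(u)=ua$ commute with $G$ and satisfy $\alpha\beta=1\ne\beta\alpha$. Their matrices have finitely many nonzero entries in each row and column. So they have transposes $\alpha^*,\beta^*:V\to V$, which also commute with $G$. Choose $v\ne0$ in the image of $1-\beta\alpha$. Choose $w_0$ with $\langle v,w_0\rangle=1$, and put $w=(1-\beta\alpha)^*w_0$. Then
$$\alpha v=0,\qquad\langle v,w\rangle=1,\qquad\langle\beta u,w\rangle=0\quad\textrm{for all }u\in V.$$
For $g\in G$ and $i\in\N$, let $v_{g,i}=\beta^i(gv)$ and $w_{g,i}=(\alpha^*)^i(gw)$. The relations above give
\begin{equation}\label{eqn:pairing}
\langle v_{g,i},w_{h,j}\rangle=\langle\alpha^j\beta^i(gv),hw\rangle=
\begin{cases}\langle v,g^{-1}hw\rangle&\textrm{if }i=j,\\0&\textrm{if }i\ne j.\end{cases}
\end{equation}

Let $\zeta=e^{2\pi\sqrt{-1}/\ell}$, and let $M_{|K|}$ act on $\C^K$. For $u\in V$, define two unitaries in $M_{|K|}^{\otimes G}$. At the site $g$, the unitary $\mathsf X(u)$ translates $K$ by the coefficient $u(g)$, and $\mathsf Z(u)$ multiplies by the character $t\mapsto\zeta^{\langle t,u(g)\rangle}$. Both $\mathsf X$ and $\mathsf Z$ are equivariant homomorphisms from the additive group $V$, and
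$$\mathsf Z(u')\mathsf X(u)=\zeta^{\langle u,u'\rangle}\mathsf X(u)\mathsf Z(u').$$

Since $d=2|K|$, the $d$-shift contains $M_{|K|}^{\otimes G}\,\overline{\otimes}\,L^\infty(Y)$, where $Y$ is the classical shift on two equally likely symbols. The set $L=\{g\ne e:\langle v,gw\rangle\ne0\}$ is finite, and $G$ acts essentially freely on $Y$. So there is a measurable $\chi:Y\to\N$ with $\chi(g^{-1}y)\ne\chi(y)$ for all $g\in L$ and almost every $y$. Fix a bijection $\theta:\N\times\N\to\N$. For $(g,k)\in G\times\N$, define unitary-valued functions on $Y$ by
$$\mathsf X_{g,k}(y)=\mathsf X(v_{g,i}),\qquad\mathsf Z_{g,k}(y)=\mathsf Z(w_{g,i}),\qquad\textrm{where }i=\theta(k,\chi(g^{-1}y)).$$

By \eqref{eqn:pairing}, $\mathsf Z_{g,k}\mathsf X_{g,k}=\zeta\,\mathsf X_{g,k}\mathsf Z_{g,k}$. Both unitaries have order $\ell$, so they generate a copy of $M_\ell$. Now let $(g,k)\ne(h,k')$. At a given point $y$, either the two indices $i$ are different, or $g\ne h$ and $\chi(g^{-1}y)=\chi(h^{-1}y)$. In the second case $g^{-1}h\notin L$. In both cases \eqref{eqn:pairing} shows that the two copies of $M_\ell$ commute.

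An element $f\in G$ carries the copy indexed by $(g,k)$ to the one indexed by $(fg,k)$. By uniqueness of the trace on a matrix algebra, these copies generate $R^{\otimes G}$ with its shift action, where $R=M_\ell^{\otimes\N}$ is the hyperfinite II$_1$ factor. Since $R$ contains $M_D$ unitally for every $D$, the $D$-shift embeds in the $d$-shift.
\end{proof}

\end{document}
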